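\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=16cm,textheight=22cm,centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mat}{\mathrm{M}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Nr}{\mathrm{Nr}}
\newcommand{\Per}{\mathcal{P}}
\newcommand{\Wh}{\mathcal{W}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\eps}{\epsilon}

\title{A limit formula for compact toric periods on $\GL_n$}
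\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be a number field of degree $n\ge 14$, viewed as a maximal torus of $\GL_n$ over $\Q$. We show that the toric period of a cusp form converges to an Euler product along an explicit sequence of test vectors, and that this product can be made non-zero. Hence every cuspidal representation has a non-zero period over every such torus, against every Hecke character compatible with its central character. The obstructions in Waldspurger's theorem have no counterpart in these ranks.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Toric Periods in Higher Rank}

Let $E$ be a number field of degree $n$. Multiplication embeds $T=\mathrm{Res}_{E/\Q}\,\mathbb{G}_m$ in the group $G\simeq\GL_n$ of linear automorphisms of $E$. If $Z$ is the center of $G$, the quotient $[T]=Z(\A)T(\Q)\backslash T(\A)$ is compact. Let $\pi$ be a unitary cuspidal representation of $G(\A)$ with central character $\omega$, and let $\chi$ be a Hecke character of $E$ which restricts to $\omega$ on $\A^\times$. We study the period
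\[
\Per(\varphi,\chi)=\int_{[T]}\varphi(t)\chi^{-1}(t)\,dt,\qquad \varphi\in\pi .
\]

For $n=2$, Waldspurger \cite{Wa} proved that it is non-zero on $\pi$ exactly when two conditions hold:
\begin{itemize}
\item[(1)] each $\pi_v$ carries a non-zero $(T(\Q_v),\chi_v)$-equivariant functional;
\item[(2)] $L(1/2,\pi_E\otimes\chi^{-1})\neq0$.
\end{itemize}
Either condition can fail. For $n\ge3$ the torus is not a spherical subgroup, and no such description is available. The periods still arise naturally. They are the Weyl sums for the packets of periodic torus orbits studied by Einsiedler, Lindenstrauss, Michel and Venkatesh \cite{ELMV}, who point out that a relation with $L$-functions of $\GL_n$ is not expected. They also define the toroidal forms of Zagier \cite{Za}. Cornelissen and Lorscheid \cite{CL} determined the toroidal forms on $\GL_2$ and raised the case of $\GL_n$, noting the lack of an analogue of Waldspurger's work. The basic question is to decide for which triples $(\pi,E,\chi)$ the period vanishes.

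\subsection{The Main Results}

We answer this question when $n\geq14$.

\begin{theorem}\label{ThmNV}
Let $n\ge14$. For every $E$, $\pi$ and $\chi$ as above there is $\varphi\in\pi$ with $\Per(\varphi,\chi)\neq0$.
\end{theorem}

The theorem comes from a limit formula, which replaces the missing period formula. Fix an algebraic integer $\alpha$ generating $E$, and identify $G$ with $\GL_n$ by the basis $1,\alpha,\dots,\alpha^{n-1}$. Let $\varphi\in\pi$ have Whittaker function $W=\prod_vW_v$. For a large prime $p$, let $\varphi_p\in\pi$ be obtained by replacing the spherical function $W_p$ with the function $W_p^\sharp$ of Lemma \ref{LemTest}. Put
\[
v_p=\vol\big(\Q_p^\times\backslash\Q_p^\times\,\Z_p[p^2\alpha]^\times\big)\asymp p^{-n(n-1)}.
\]

\begin{theorem}\label{ThmLim}
Let $n\ge14$. Then $|W|$ is integrable on $Z(\A)\backslash T(\A)$, and
\[
\lim_{p\to\infty}\frac{\Per(\varphi_p,\chi)}{v_p}=\prod_v\int_{Z(\Q_v)\backslash T(\Q_v)}W_v(t)\chi_v^{-1}(t)\,dt .
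\]
\end{theorem}

\begin{corollary}\label{Cor}
Let $n\ge14$ and fix $E$.
\begin{itemize}
\item[(1)] The restrictions to $T(\A)$ of the forms in $\pi$ are dense in $L^2([T],\omega)$.
\item[(2)] For every non-zero $\varphi\in\pi$ and every $\chi$ there is $g\in G(\A)$ with $\int_{[T]}\varphi(tg)\chi^{-1}(t)\,dt\ne0$. In particular, if $\omega=1$, no non-zero form in $\pi$ is toroidal for $T$.
\end{itemize}
\end{corollary}

\begin{remark}
(1) Nothing is assumed about the local components of $\pi$ and $\chi$, or about the signature and Galois group of $E$. The Ramanujan conjecture is not used.

(2) Theorem \ref{ThmNV} is false for $n=2$. We do not decide the cases $3\le n\le13$. Our local results hold for $n\ge7$, and the number $14$ comes from the comparison of exponents in \S\ref{SecFar}.
\end{remark}

Here is the idea of the proof. The function $W_p^\sharp$ is a Howe vector \cite{Ch}. The form $\varphi_p$ has small $L^2$-norm but a peak of size $1$ in the cusp, a phenomenon related to the large values found by Brumley and Templier \cite{BT}. With our choice of basis the torus passes through the peak, and $\varphi_p$ is invariant under the units of the order $\Z_p[p^2\alpha]$. The peak contributes the Euler product. To show that it dominates, we need two estimates which lose no power of $p$ at the peak itself. One bounds $\varphi_p$ at the point given by an ideal of $\Z[p^2\alpha]$, in terms of the successive minima of that ideal. The other counts the ideals with given minima; it is an arithmetic relative of the Brill--Noether theory of plane curves \cite{LV}. It then remains to show that the local integrals are not identically zero. This does not follow from the Kirillov model, since $T$ meets the mirabolic subgroup trivially. We use vectors localized at a well chosen nilpotent element, in the spirit of the orbit method of Nelson and Venkatesh \cite{NV}.

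We close with a comparison to earlier results in higher rank. Wielonsky \cite{Wi} computed the toric periods of Eisenstein series of type $(n-1,1)$ as Hecke $L$-functions, and these are the periods estimated in \cite{ELMV}. For cusp forms, the globalization theorem of Prasad and Schulze-Pillot \cite[Theorem 4.1]{PS} produces some $\pi$ with a non-zero period for a given pair $(E,\chi)$, but it says nothing about a given $\pi$. In Theorem \ref{ThmNV} all three data are prescribed.

\subsection{Notation}

Let $B$ and $B^-$ be the upper and lower triangular subgroups of $\GL_n$, let $U$ be the unipotent radical of $B$, and let $P$ be the mirabolic subgroup of matrices with last row $(0,\dots,0,1)$. We write $\fg,\fb,\fu$ for the Lie algebras of $G,B,U$. The trace form identifies $\fb$ with $\fu^\perp$. The standard basis is $e_1,\dots,e_n$, and the standard flag is $V=(V_k)$. The matrix $f$ has ones on the subdiagonal and zeros elsewhere. The matrix of $\alpha$ is a companion matrix, so it lies in $f+\fb$. A flag $V'$ is \emph{Hessenberg} for a matrix $C$ if $CV'_k\subset V'_{k+1}$ for all $k<n$.

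Let $\psi$ be the standard character of $\A/\Q$. Whittaker models $\Wh(\pi_v)$ are taken with respect to $u\mapsto\psi(\tr f(u-1))=\psi(\tr\alpha(u-1))$. For a prime $q$, the principal congruence subgroup of level $q^j$ in $\GL_n(\Z_q)$ is $K(q^j)$. We use right Haar measure on $P$. The measure on $Z(\Q_q)\backslash T(\Q_q)$ gives volume $1$ to the image of the units of the maximal order. We put
\[
N=n(n-1)/2,\qquad \kappa_k=\min(k,n-k).
\]
Implied constants may depend on $\alpha$, $\varphi$, $\chi$ and $\eps>0$, but never on $p$.

\section{Preliminaries}

\subsection{Whittaker Models}

We use the following standard facts.

\begin{itemize}
\item[(W1)] \cite{Sh,JS} We have $\varphi(g)=\sum_{\gamma\in U(\Q)\backslash P(\Q)}W(\gamma g)$, absolutely and locally uniformly. For $\eps>0$,
\[
\int_{P(\Q)\backslash P(\A)}|\varphi(g)|^2|\det g|^\eps dg=\prod_v\int_{U(\Q_v)\backslash P(\Q_v)}|W_v(g)|^2|\det g|_v^\eps\,dg<\infty .
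\]
For $\eps\ge0$, the local factor of a normalized spherical function is $L(1+\eps,\pi_v\times\tilde\pi_v)/\zeta_v(n+n\eps)$.
\item[(W2)] \cite{Be,Ba} The formula $\|W_v\|^2=\int_{U\backslash P}|W_v|^2$ defines a $G(\Q_v)$-invariant norm on $\Wh(\pi_v)$.
\item[(W3)] (Howe; see \cite[\S5]{Ch}) Let $q$ be a prime, let $Q$ be a large power of $q$, and put $a=\diag(1,Q^2,\dots,Q^{2n-2})$. There is $W\in\Wh(\pi_q)$ with $W(1)=1$ and $W(gaka^{-1})=\psi(Q^{-2}\tr f(k-1))W(g)$ for $k\in K(Q)$.
\item[(W4)] \cite{Wl,CHM} The smooth representation $\pi_\infty$ is a quotient of a principal series $I$ induced from $B^-(\R)$. On the functions supported in the open cell $B^-U$, a non-zero continuous Whittaker functional on $I$ is a non-zero multiple of integration over $U(\R)$ against the inverse character.
\end{itemize}

Let $g^\iota=w\,{}^tg^{-1}w^{-1}$, where $w$ is antidiagonal with alternating signs. This involution preserves $U$ and its character, and carries $\pi$ to $\tilde\pi$.

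We also need an elementary estimate. Give $E\otimes\R$ a fixed Euclidean norm. Let $\zeta\in(E\otimes\R)^\times$, and let $\rho_1\ge\dots\ge\rho_n$ be the absolute values of its $n$ complex conjugates. Then
\begin{equation}\label{Vand}
|\zeta\wedge\zeta\alpha\wedge\dots\wedge\zeta\alpha^{k-1}|\asymp\rho_1\cdots\rho_k .
\end{equation}
This follows from the Cauchy--Binet formula, since the Vandermonde determinants of the conjugates of $\alpha$ are non-zero.

\subsection{A Nilpotent Element Orthogonal to the Torus}

Let $F$ be a field of characteristic $0$. If $A\in f+\fb$, then $e_1,Ae_1,\dots,A^{n-1}e_1$ are the columns of an element of $U(F)$. Hence $A$ is conjugate under $U(F)$ to the companion matrix of its characteristic polynomial.

\begin{lemma}\label{LemNil}
Let $n\ge7$, and let $C$ be the companion matrix of a monic $H\in F[x]$ of degree $n$. Suppose that $d_1,\dots,d_n\in F$ are distinct, with $\sum d_i=-\tr C$ and $\sum d_i^2=\tr C^2$. Then there is $X\in\fb$ with diagonal $(d_i)$ such that:
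\begin{itemize}
\item[(1)] $\xi=C+X$ is nilpotent;
\item[(2)] $\tr(\xi C^k)=0$ for all $k\ge0$;
\item[(3)] $V$ is the only flag which is stable under $X$ and Hessenberg for $C$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $D=\diag(d_i)$. For $\Xi\in f+\fb$ write
\[
\Delta(x,z)=\det(x+D-z\Xi)=\sum_k\Delta_k(x)z^k,\qquad \Delta_0=\prod_i(x+d_i).
\]
Expanding in principal minors gives, for $0\le k<n$,
\begin{equation}\label{Tri}
\Delta_{k+1}=-\sum_{i=1}^{n-k}\Xi_{i,i+k}\frac{\Delta_0}{(x+d_i)\cdots(x+d_{i+k})}+\big(\text{terms in the }\Xi_{i,j}\text{ with }j-i<k\big).
\end{equation}
The $n-k$ quotients in the sum form a basis of the polynomials of degree $<n-k$, as one sees by evaluating at $-d_1,-d_2,\dots$. So $\Xi\mapsto\Delta$ is a bijection onto the polynomials of total degree $\le n$ with the given $\Delta_0$, and its inverse is polynomial.

By hypothesis $\deg(\Delta_0-H)\le n-3$. We may therefore take
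\[
\Delta=H(x)+(1-z)^2\sum_{j=0}^{n-3}G_j(x)z^j,\qquad G_0=\Delta_0-H,
\]
with arbitrary $G_j$ of degree $\le n-3-j$ for $j\geq1$. The homogeneous part of degree $n$ is $\det(x-z\Xi)=x^n$, so $\Xi$ is nilpotent. The matrix $A=\Xi-D$ has characteristic polynomial $\Delta(x,1)=H$. The equation $\partial_z\Delta(x,1)=0$ says that $\tr(\Xi\operatorname{adj}(x-A))=0$, so $\tr(\Xi A^k)=0$ for all $k$.

We claim that the entries $\Xi_{i,i+1}$ and $\Xi_{n-2,n}$ are non-constant functions of the $G_j$. Change $G_2$ by $\delta G$. By \eqref{Tri}, the change in $\Xi_{i,i+1}$ is a non-zero multiple of the sum of the residues of $\delta G/\Delta_0$ at $-d_1,\dots,-d_i$. Take $\delta G/\Delta_0=\prod_{j\in S}(x+d_j)^{-1}$, where $S$ has one element on one side of $i+\frac12$ and four on the other. This is possible as $n\ge7$, and the sum of residues is then non-zero. Next, adding a non-zero constant to $G_3$ changes $\Xi_{n-2,n}$, by \eqref{Tri} with $k=2$ and $x=-d_n$. This proves the claim, and we choose the $G_j$ so that all these entries are non-zero.

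Now every column of $A$ except the first has at least two non-zero entries off the diagonal. A $D$-stable flag is a coordinate flag. If it is Hessenberg for $A$, its line must therefore be $Fe_1$, and then the flag is $V$. Finally write $A=uCu^{-1}$ with $u\in U(F)$, and put $X=u^{-1}Du$.
\end{proof}

As the $d_i$ are distinct, $\operatorname{ad}X$ is invertible on $\fg/\fb$. Also $C^ke_1=e_{k+1}$ for $k<n$, so $F[C]\cap\fb=F$. We will use these two facts repeatedly.

\section{Local Computations}

\subsection{The Test Vector at the Auxiliary Prime}

Let $\pi_p$ be unramified. From now on
\[
\lambda=p^2,\qquad\theta=\lambda\alpha,\qquad R=\Z[\theta],\qquad R_p=R\otimes\Z_p,\qquad a=\diag(1,\lambda,\dots,\lambda^{n-1})\in G(\Q_p).
\]
Then $a\Z_p^n=R_p$. The matrix $a^{-1}\theta a$ is the companion matrix of $\theta$, which is congruent to $f$ modulo $p^2$. Put $J=aK(p)a^{-1}$, and let $\Theta(k)=\psi(\lambda^{-1}\tr f(k-1))$. This is a character of $K(p)/K(p^2)$.

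\begin{lemma}\label{LemTest}
There is $W_p^\sharp\in\Wh(\pi_p)$ with $W_p^\sharp(1)=1$ and the following properties.
\begin{itemize}
\item[(1)] $W_p^\sharp(gaka^{-1})=\Theta(k)W_p^\sharp(g)$ for $k\in K(p)$.
\item[(2)] $W_p^\sharp$ is right invariant under $R_p^\times$.
\item[(3)] Its restriction to $P(\Q_p)$ has support $U(\Q_p)(J\cap P)$, and $\|W_p^\sharp\|^{-2}\asymp\prod_{i<j}(\lambda^{j-i}/p)$.
\end{itemize}
\end{lemma}

\begin{proof}
Being generic and unramified, $\pi_p$ is a full principal series. Realize it on functions on $B^-(\Z_p)\backslash\GL_n(\Z_p)$. Let $h$ be supported on $B^-(\Z_p)K(p)$, with $h(bk)=\Theta(k)$. It is well defined because $\Theta$ is trivial on $B^-\cap K(p)$, and it is a $\Theta$-eigenvector. An element of $a^{-1}R_p^\times a$ is congruent modulo $p^2$ to some $z\in\Z_p[f]^\times$. Such a $z$ lies in $B^-(\Z_p)$ and commutes with $f$, so
\[
h(bkz)=\Theta(z^{-1}kz)=\Theta(k)=h(bk).
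\]
Thus the Whittaker function $W^\sharp$ of $\pi_p(a)h$ satisfies (1) and (2).

Put $W_0(g)=W^\sharp(aga^{-1})$. Suppose that $W_0(g)\ne0$ with $g\in\GL_j$ and $j<n$. Translate $g$ on the right by the elements of $U\cap K(p)$ supported in column $j+1$. Comparing the left and right characters shows that the last row of $g$ is congruent to $(0,\dots,0,1)$ modulo $p$. Hence $g\in U\cdot\GL_{j-1}\cdot(K(p)\cap\GL_j)$. Descending induction on $j$ shows that $W^\sharp|_P$ is supported in $U(J\cap P)$. By (W2) we get $W^\sharp(1)\neq0$, and we normalize this value to be $1$. Then
\[
\|W^\sharp\|^{-2}=\frac{\vol(J\cap U\cap\GL_{n-1})}{\vol(J\cap\GL_{n-1})}\asymp p^{(n-1)^2}\prod_{i<j<n}\frac{\lambda^{j-i}}p=\prod_{i<j\le n}\frac{\lambda^{j-i}}p.\qedhere
\]
\end{proof}

\subsection{Non-vanishing at a Finite Place}

\begin{proposition}\label{PropFin}
Let $n\ge7$. For every $\alpha$ and every prime $q$ there is $W\in\Wh(\pi_q)$ with
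\[
\int_{Z(\Q_q)\backslash T(\Q_q)}W(t)\chi_q^{-1}(t)\,dt\ne0 .
\]
\end{proposition}

\begin{proof}
On the hyperplane $\sum d_i=0$ the form $\sum d_i^2$ is non-degenerate in at least five variables. So it is isotropic over $\Q_q$, its zeros are Zariski dense in its cone, and some zero has distinct coordinates. Apply Lemma \ref{LemNil} with $H=x^n$ and $C=f$. We obtain $X$ and $\xi=f+X=u_0fu_0^{-1}$, with $u_0\in U(\Q_q)$.

Let $Q$ be a large power of $q$, and conjugate everything by the matrix $a$ of (W3). The torus becomes $\Q_q[C]^\times$, where $C$ is now the companion matrix of $Q^2\alpha$, so that $C\equiv f\bmod Q^2$. We have a Whittaker functional $\Lambda$ for the character $\psi_Q(u)=\psi(Q^{-2}\tr C(u-1))$. We must find a vector $w$ with $\int\Lambda(\pi_q(t)w)\chi_q^{-1}(t)\,dt\neq0$.

Translating the Howe vector by $u_0$ gives a vector $w_0$ with $\Lambda(w_0)\neq0$ and
\begin{equation}\label{Eig}
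\pi_q(k)w_0=\psi(Q^{-2}\tr\xi(k-1))w_0\qquad(k\in K(q^cQ)),
\end{equation}
where $c\geq 0$ depends only on $u_0$. Fix a large integer $e$, and let $w$ be the average of $\psi_Q^{-1}(u)\pi_q(u)w_0$ over $u\in U\cap K(q^{-e}Q)$. Below, $O(Q)$ denotes a quantity with entries in $q^{-c'}Q\Z_q$, where $c'$ depends neither on $e$ nor on $Q$, once $Q$ is large in terms of $e$.

We first locate the support. The vector $\pi_q(u)w_0$ satisfies \eqref{Eig} with $u\xi u^{-1}$ in place of $\xi$. The matrix $X_u=u\xi u^{-1}-C$ lies in $\fb$, and it tends to $X$ uniformly in $u$ as $Q$ grows. Suppose that $\Lambda(\pi_q(tu)w_0)\neq0$. Let $Y\in t^{-1}\fu t\cap q^cQ\Mat_n(\Z_q)$, and insert $1+Y$ between $t$ and $u$. Since $t$ commutes with $C$, the two equivariance properties give $\psi(Q^{-2}\tr X_uY)=1$. Hence
\begin{equation}\label{Supp}
X_u\in t^{-1}\fb t+O(Q).
\end{equation}
The flag $t^{-1}V$ is Hessenberg for $C$. Any limit of such flags, as $Q$ grows, is Hessenberg for $f$ and stable under $X$, so it equals $V$. By compactness $t^{-1}V=(1+Y^-)V$, with $Y^-$ strictly lower triangular and small. As $\operatorname{ad}X$ is invertible on $\fg/\fb$, \eqref{Supp} gives $Y^-=O(Q)$. Looking at $t^{-1}e_1$, we find that up to a scalar
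\begin{equation}\label{Small}
t=1+\sum_{k=1}^{n-1}t_kC^k,\qquad t_k=O(Q).
\end{equation}

Now let $t$ be of the form \eqref{Small}. We have $t^{-1}u^{-1}tu\equiv1+[t,u]\bmod q^{-O(e)}Q^3$. So \eqref{Eig} gives
\[
\psi_Q^{-1}(u)\Lambda(\pi_q(tu)w_0)=\psi\big(Q^{-2}\tr([\xi,t](u-1))\big)\,\Lambda(\pi_q(t)w_0).
\]
The average over $u$ of the first factor on the right is $1$ if $[\xi-C,t]\in\fb+q^eQ\Mat_n(\Z_q)$, and $0$ otherwise. For $e$ large, this condition forces $t_k\in q^cQ\Z_q$, again by the invertibility of $\operatorname{ad}X$. For such $t$ we have $\chi_q(t)=1$. We also have $\Lambda(\pi_q(t)w_0)=\Lambda(w_0)$, because $\tr(\xi C^k)\in q^{-O(1)}Q^2\Z_q$ by Lemma \ref{LemNil}\,(2). The integral is therefore $\Lambda(w_0)$ times the volume of a neighborhood of $1$.
\end{proof}

\subsection{Non-vanishing at the Real Place}

\begin{lemma}\label{LemDecay}
Let $a_r=\diag(r^{n-1},\dots,r,1)$ with $r\ge1$. There are a continuous seminorm $\nu$ on $\Wh(\pi_\infty)$ and an integrable function $\mathfrak m$ on $Z(\R)\backslash T(\R)$ such that $|W(a_rt)|\le r^{O(1)}\nu(W)\mathfrak m(t)$.
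\end{lemma}

\begin{proof}
Let $y$ be a positive diagonal matrix with last entry $1$, let $y_k$ be the ratio of its $k$-th entry to the next, and let $g\in\mathrm O(n)$. The translate by $y$ of a fixed neighborhood of $1$ in $U\backslash P$ has measure $\asymp\prod y_k^{-k(n-1-k)}$. By (W2) and Sobolev's inequality, $|W(yg)|^2\ll\nu(W)^2\prod y_k^{k(n-1-k)}$. Using $\iota$, we get the same bound with exponents $(n-k)(k-1)$. The geometric mean of the two bounds has all its exponents positive. By \eqref{Vand} with $\zeta=t^{-1}$, the Iwasawa coordinates of $t\in T(\R)$ satisfy $y_k\asymp\rho_{k+1}/\rho_k$. A product of positive powers of these ratios is integrable on $Z(\R)\backslash T(\R)$.
\end{proof}

\begin{proposition}\label{PropInf}
Let $n\ge7$, and suppose that $n\tr\alpha^2>(\tr\alpha)^2$. For every large integer $r$, after replacing $\alpha$ by $r\alpha$, there is $W\in\Wh(\pi_\infty)$ with
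\[
\int_{Z(\R)\backslash T(\R)}W(t)\chi_\infty^{-1}(t)\,dt\ne0 .
\]
\end{proposition}

\begin{proof}
We keep the basis attached to $\alpha$, and write $C$ for the matrix of $\alpha$. Passing to $r\alpha$ leaves $U$ unchanged, and replaces its character by $\psi_r(u)=\psi(r\Phi(u))$, where $\Phi(u)=\tr f(u-1)$. By hypothesis, the two equations of Lemma \ref{LemNil} define a real sphere of positive radius. So they have a solution with distinct $d_i$, and we obtain $X$ and $\xi=C+X$. Write $\xi_u=u^{-1}fu$, and let $u_1\in U(\R)$ satisfy $\xi_{u_1}=\xi$.

Take $I$ as in (W4). Let $\Lambda_r$ be the $\psi_r$-Whittaker functional on $I$ which factors through $\pi_\infty$ and equals $\int_U(\cdot)\psi_r^{-1}$ on the open cell. It is a complex power of $r$ times $\Lambda_1\circ I(a_r)$, so Lemma \ref{LemDecay} applies to it. Let $h\ge0$ be a smooth function on $U(\R)$, supported near $u_1$, with $h(u_1)>0$. Regard $h\psi_r$ as an element of $I$, and put
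\[
F_r(t)=\Lambda_r\big(I(t)(h\psi_r)\big).
\]
We show that $\int F_r\chi_\infty^{-1}\ne0$ for large $r$.

\emph{Near the identity.} Write $t=1+\sum_{k=1}^{n-1}t_kC^k$, and $ut=b\,u_t$ with $b\in B^-$ and $u_t\in U$. Then
\[
F_r(t)=\int_U\mu(u,t)\,h(u_t)\,\psi\big(r(\Phi(u_t)-\Phi(u))\big)\,du,
\]
where $\mu$ is smooth and $\mu(u,1)=1$. We have $\Phi(u_t)-\Phi(u)=\sum_kt_kM_k(u,t)$ with $M_k$ smooth and $M_k(u,1)=\tr(\xi_uC^k)$. The map $M=(M_k)$ vanishes at $(u_1,1)$. Its differential in $u$ at that point is $Y\mapsto(\tr(Y[C^k,X]))_k$. This is onto, because $[y,X]\in\fb$ with $y\in\R[C]$ forces $y$ to be scalar.

Fix a cutoff $\eta(t)$ which equals $1$ near the identity and has small support. If the support of $h$ is small, we may use the $M_k$ as part of a system of coordinates for $u$. We get
\[
\int\eta F_r\chi_\infty^{-1}=\iint_{\R^{n-1}\times\R^{n-1}}\psi(r\,\mathbf t\cdot M)\,A(\mathbf t,M)\,d\mathbf t\,dM=r^{1-n}\big(A(0,0)+o(1)\big).
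\]
Here $\mathbf t=(t_k)$, the amplitude $A$ is smooth with compact support, and $A(0,0)>0$.

\emph{Away from the identity.} Let $t$ lie in the support of $1-\eta$. The flag $t^{-1}V$ is Hessenberg for $C$, and it avoids a fixed neighborhood of $V$, since $t^{-1}e_1$ determines $t$. By Lemma \ref{LemNil}\,(3) and compactness, there is a unit vector $Y\in t^{-1}\fu t$ with $|\tr XY|\gg1$. After shrinking the support of $h$, the function $\sigma(u)=\tr((\xi_u-C)Y)$ satisfies $|\sigma|\gg1$ on it, uniformly in $t$.

Write $\psi(x)=e^{\tau x}$ on $\R$. Then
\[
dI(Y)(h\psi_r)=\big(\tau r\tr(\xi_uY)\,h+L_Yh\big)\psi_r ,
\]
where $L_Y$ is a first order operator, linear in $Y$ and independent of $r$. On the other hand $\Lambda_r\circ I(t)\circ dI(Y)=\tau r\tr(CY)\,\Lambda_r\circ I(t)$. Hence $F_r(t)$ is unchanged if we replace $h$ by $-(\tau r)^{-1}L_Y(h/\sigma)$. Do this $j$ times and apply Lemma \ref{LemDecay}. The result is $F_r(t)\ll_jr^{c-j}\mathfrak m(t)$, with $c$ independent of $j$. So this part of the integral is $O(r^{-n})$.
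\end{proof}

\section{Proof of the Main Theorems}

\subsection{Reduction to a Count of Ideals}

For $x\in T(\A)$, let $I(x)=E\cap x_{\mathrm{fin}}(R\otimes\hat\Z)$. This is a locally principal fractional $R$-ideal. We give it the norm $|v|_x=|x_\infty^{-1}v|$, so that it is the Euclidean lattice attached to the point $xa$ of $G(\Q)\backslash G(\A)$. Let $\mu_1\le\dots\le\mu_n$ be its successive minima, and put
\[
y_{ij}=\mu_j/\mu_i,\qquad s_k=\lambda/y_{k,k+1}\qquad(1\le k<n).
\]
These depend only on the image of $x$ in $[T]$. We have $|\theta v|_x\ll\lambda|v|_x$, and $\theta$ preserves no proper non-zero subspace of $E$. So $\mu_{k+1}\ll\lambda\mu_k$, and
\[
1\ll s_k\le\lambda .
\]
The peak is the region where all the $s_k$ are bounded. For a tuple $\mathbf S=(S_k)$ of powers of $2$, with $S_k\geq 1$, let $Y(\mathbf S)$ be the set of $x\in[T]$ with $S_k\le\max(1,s_k)<2S_k$ for all $k$. Put $m=\lfloor n/2\rfloor$. The next proposition is proved in \S\ref{SecCount}.

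\begin{proposition}\label{PropCount}
There is a constant $c_0>0$ such that the following hold for all large $p$.
\begin{itemize}
\item[(1)] $\vol Y(\mathbf S)\ll v_p\prod_kS_k^{n/2+\eps}$.
\item[(2)] If $S_mS_{m+1}\le c_0\lambda$, then $\vol Y(\mathbf S)\ll v_p\prod_kS_k^{2\kappa_k+\eps}$.
\item[(3)] For each $S$ there is a compact set $\Omega_S\subset Z(\A)\backslash T(\A)$, independent of $p$, with this property. If $p$ is large in terms of $S$ and $\prod S_k\le S$, then every point of $Y(\mathbf S)$ has a representative $x\in\Omega_S$ with $x_p\in\Q_p^\times R_p^\times$.
\end{itemize}
\end{proposition}

\subsection{A Pointwise Bound}

\begin{proposition}\label{PropPoint}
For $x\in T(\A)$ we have
\[
|\varphi_p(x)|\ll\prod_ks_k^{-c_k+\eps},\qquad c_k=\frac{\kappa_k(n-\kappa_k-1)}2-\frac n4 .
\]
\end{proposition}

\begin{proof}
By reduction theory $xa=\gamma zbg$, where $\gamma\in G(\Q)$, $z\in Z(\A)$, $g\in\mathrm O(n)\times\GL_n(\hat\Z)$, and $b\in P(\R)$ lies in a Siegel set. The $i$-th diagonal entry of $b$ is $\asymp y_{in}$. Put $\Phi=\pi(ga^{-1})\varphi_p$, so that $|\varphi_p(x)|=|\Phi(b)|$. Since $K(p)$ is normal in $\GL_n(\Z_p)$, it acts on $\Phi$ by a character which is trivial on $K(p^2)$. Hence $|\Phi|$ is right invariant under a principal congruence subgroup of level $pM_0$, with $M_0$ fixed. Let $\mathcal K$ be the intersection of this subgroup with $P$. Its volume is $\asymp p^{-n(n-1)}=\lambda^{-N}$. Put
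\[
\Delta=\det b\asymp\prod_{i<n}y_{in}=\lambda^N\prod_ks_k^{-k}.
\]

Let $\mathcal U$ be a fixed compact neighborhood of $1$ in $P(\R)$. The set $b\,\mathcal U\times\mathcal K$ has measure $\asymp\Delta\lambda^{-N}$. Suppose that two of its points differ by $\gamma'\in P(\Q)$. Then $\gamma'$ is integral, $\gamma'\equiv1\bmod p$, and $\gamma'_{ij}\ll\mu_j/\mu_i$. So the set maps to $P(\Q)\backslash P(\A)$ with multiplicity at most
\[
\mathcal M\ll\prod_{i<j}\max(1,y_{ij}/p).
\]
Sobolev's inequality on $\mathcal U$ now gives
\begin{equation}\label{Sob}
|\Phi(b)|^2\,\Delta^{1+\eps}\lambda^{-N}\ll\mathcal M\sum_D\int_{P(\Q)\backslash P(\A)}|D\Phi|^2|\det|^\eps,
\end{equation}
where $D$ runs over a fixed finite set of invariant differential operators.

We evaluate the integrals by (W1). The product over $v\ne p$ is $O(1)$, since there the Whittaker functions are translates of fixed ones by elements of compact groups. At $p$ the Whittaker function is invariant under $K(p^2)$. On its support, the ratios of consecutive diagonal entries in the Iwasawa decomposition have absolute value at most $\lambda$. So $|\det|_p\le\lambda^N$ on its support in $P$. By (W2), the factor at $p$ is at most $\lambda^{N\eps}\|W_p^\sharp\|^2$. Insert this and Lemma \ref{LemTest}\,(3) into \eqref{Sob}:
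\[
|\Phi(b)|^2\ll\prod_ks_k^{k(1+\eps)}\prod_{i<j}\frac{\max(p,y_{ij})}{\lambda^{j-i}}=\prod_ks_k^{k(1+\eps)-k(n-k)}\prod_{i<j}\max(1,p/y_{ij}).
\]
For a pair $i<j$, take $k=\lfloor(i+j)/2\rfloor$. Then $i\le k<j$, so $p/y_{ij}\le s_k/p\le s_k^{1/2}$. Each $k$ arises from at most $2\kappa_k$ pairs. After renaming $\eps$, we obtain
\begin{equation}\label{OneSide}
|\varphi_p(x)|^2\ll\prod_ks_k^{-k(n-k)+\kappa_k+k+\eps}.
\end{equation}

Apply the same argument to the form $g\mapsto\Phi(g^\iota)$ at the point $b^\iota$, whose ratios are those of $b$ in reverse order. The norm at $p$ is unchanged. Indeed, $W\mapsto\|W\circ\iota\|$ is an invariant norm on $\Wh(\pi_p)$, and by (W1) it agrees with $\|\cdot\|$ on the spherical vector. We get \eqref{OneSide} with the summand $k$ in the exponent replaced by $n-k$. The geometric mean of the two bounds is the assertion.
\end{proof}

\subsection{Contribution Away from the Peak}\label{SecFar}

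\begin{lemma}\label{LemFar}
Let $n\ge14$. There is $\delta>0$ such that $\int_{Y(\mathbf S)}|\varphi_p|\ll v_p\prod_kS_k^{-\delta}$ for all $\mathbf S$.
\end{lemma}

\begin{proof}
First suppose that $S_mS_{m+1}\le c_0\lambda$. By Propositions \ref{PropCount}\,(2) and \ref{PropPoint}, it suffices to check that
\[
c_k-2\kappa_k=\frac{\kappa_k(n-\kappa_k-5)}2-\frac n4>0 .
\]
This expression is concave in $\kappa_k$. Its values at $1$ and at $n/2$ are $(n-12)/4$ and $n(n-12)/8$, which are positive.

Now suppose that $S_mS_{m+1}>c_0\lambda$. By Proposition \ref{PropCount}\,(1), the integral is $\ll v_p\prod S_k^{-e_k+\eps}$, where $e_k=c_k-n/2$. We have
\[
e_1=e_{n-1}=-\frac{n+4}4,\qquad e_k\ge\frac{n-12}4\quad(2\le k\le n-2),\qquad e_m,\,e_{m+1}\ge\frac{n(n-8)}8 .
\]
Since $n\ge14$, we have $n^2-12n-16>0$. So there is a number $\beta$ with $(n+4)/4<\beta<n(n-8)/16$. Moreover $S_1S_{n-1}\le\lambda^2\ll(S_mS_{m+1})^2$. We may therefore multiply the bound by $\big((S_mS_{m+1})^2/S_1S_{n-1}\big)^\beta$, and then all the exponents are negative.
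\end{proof}

\subsection{Contribution of the Peak}

Let $\Omega$ be a compact subset of $Z(\A)\backslash T(\A)$ which is a product over the places, and whose factor at almost every prime is the image of the units. For large $p$, let $\Omega^{(p)}$ be the subset where $t_p\in\Q_p^\times R_p^\times$.

\begin{lemma}\label{LemNear}
For large $p$ the set $\Omega^{(p)}$ injects into $[T]$. As $p\to\infty$,
\[
\frac1{v_p}\int_{\Omega^{(p)}}\varphi_p\chi^{-1}\to\int_\Omega W\chi^{-1},\qquad\frac1{v_p}\int_{\Omega^{(p)}}|\varphi_p|\to\int_\Omega|W| .
\]
\end{lemma}

\begin{proof}
Only finitely many classes of $E^\times/\Q^\times$ lie in $\Omega\Omega^{-1}$. For large $p$, only the trivial one lies in $\Q_p^\times R_p^\times$. This gives the injectivity.

By Lemma \ref{LemTest}\,(2), the functions $\varphi_p$, $W$ and $\chi$ are all invariant under $R_p^\times$. So it suffices to show that $\varphi_p(t)-W(t)\to0$, uniformly for $t\in\Omega$ with $t_p=1$. By Lemma \ref{LemTest}\,(3) and the Iwahori factorization, an element $\gamma\in P(\Q)$ has $W_p^\sharp(\gamma)\neq0$ only if $\gamma\in U(\Q_p)(J\cap B^-)$. The group $J\cap B^-$ lies in $K(p)$ and fixes $W_p^\sharp$. So $W_p^\sharp(\gamma)=W_p(\gamma)$ for such $\gamma$. Thus $\varphi_p(t)$ is the part of the Whittaker expansion $\sum_\gamma W(\gamma t)$ of the fixed form $\varphi$ which is indexed by these $\gamma$.

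The term $\gamma=1$ is always present. A fixed $\gamma\notin U(\Q)$ is absent for large $p$, because its reduction modulo $p$ is not upper unipotent. The claim follows from the locally uniform absolute convergence in (W1).
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{ThmLim}]
Summing Lemma \ref{LemFar} over $\mathbf S$ gives $\int_{[T]}|\varphi_p|\ll v_p$. By Lemma \ref{LemNear}, the integrals $\int_\Omega|W|$ are bounded independently of $\Omega$. Hence $|W|$ is integrable. Given $S$, choose $\Omega\supset\Omega_S$. By Proposition \ref{PropCount}\,(3), the complement of $\Omega^{(p)}$ in $[T]$ is covered by the sets $Y(\mathbf S)$ with $\prod S_k>S$. The two lemmas give
\[
\limsup_{p\to\infty}\Big|\frac{\Per(\varphi_p,\chi)}{v_p}-\int_\Omega W\chi^{-1}\Big|\ll S^{-\delta/2}.
\]
Let $S\to\infty$, with $\Omega$ exhausting $Z(\A)\backslash T(\A)$. The limit is the integral of $W\chi^{-1}$ over this group, which is the stated product.
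\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmNV}]
The trace form on $E\otimes\R$ has a positive subspace of dimension at least $n/2\geq 2$. So the inequality $n\tr\alpha^2>(\tr\alpha)^2$ defines a non-empty open cone, and this cone contains an integral generator of $E$. Replace it by a large multiple as in Proposition \ref{PropInf}.

For almost all primes $q$, let $J_q$ be the local integral of the normalized spherical function, and let $A_q$ be the integral of its absolute value. The units contribute $1$ to both, so $|J_q-1|\le A_q-1$. Theorem \ref{ThmLim}, applied to any $\varphi$ with $W(1)\ne0$, shows that $\prod A_q<\infty$. Hence the product of the $J_q$ outside some finite set of places converges to a non-zero number. At the places of that set, choose $W_v$ by Propositions \ref{PropFin} and \ref{PropInf}. The limit in Theorem \ref{ThmLim} is then non-zero, so $\Per(\varphi_p,\chi)\ne0$ for all large $p$.
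\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
The closure of the restrictions is stable under $T(\A)$ and is orthogonal to no $\chi$. This gives (1). For (2), the period is continuous on smooth vectors, and the translates of $\varphi$ span a dense subspace of them.
\end{proof}

\section{Scarcity of Skew Ideals}\label{SecCount}

We prove Proposition \ref{PropCount}. The finite ideles with a given ideal $I(x)$ form a coset of $(R\otimes\hat\Z)^\times$, whose image modulo the center has volume $\asymp v_p$. So we must count ideals and bound the possible $x_\infty$. We may multiply $x$ by $E^\times$ and by positive real scalars. Throughout, $\rho_1\ge\dots\ge\rho_n$ are the absolute values of the conjugates of $x_\infty^{-1}$.

The pairing which sends $(v,w)$ to the coefficient of $\theta^{n-1}$ in $vw$ makes $R$ self-dual. Under it $V_k^\perp=V_{n-k}$, and the dual of $I(x)$ is $I(x^{-1})$. It is a scalar multiple of a fixed pairing, so the transference theorem gives
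\begin{equation}\label{Dual}
s_k(x^{-1})\asymp s_{n-k}(x).
\end{equation}

\subsection{Counting with the Shortest Vector}

\begin{proof}[Proof of Proposition \ref{PropCount}\,(1) and (3)]
Normalize $x\in Y(\mathbf S)$ so that $1$ is a shortest vector of $I=I(x)$ and has length $1$. Then $R\subset I$ and $\rho_1\asymp1$. Put $A=\prod S_k^{n-k}$. The covolume of $I$ is $\asymp\prod\mu_k\asymp\lambda^N/A$, and that of $R$ is $\asymp\lambda^N\prod\rho_k$. Hence
\[
[I:R]\ll A,\qquad A^{-1}\ll\rho_k\ll1 .
\]
If $A$ is bounded and $p$ is large, then $I_p=R_p$. At the other primes $R$ agrees with $\Z[\alpha]$. This proves (3).

For $\sigma>1$, the sum of $[I:R]^{-\sigma}$ over the locally principal $I\supset R$ is an Euler product. Its factor at $q$ is
\[
\frac1{\vol(R_q^\times)}\int_{R_q}|\Nr z|_q^{\sigma-1}dz\le\frac{\vol(R_q)}{\vol(R_q^\times)}\le2^n,
\]
where the measure is additive. Apart from $p$ and finitely many fixed primes, this factor is that of $\zeta_E(\sigma)$. So there are $\ll A^{1+\eps}$ choices of $I$. The possible $x_\infty$ have volume $\ll A^\eps$. Thus $\vol Y(\mathbf S)\ll v_pA^{1+\eps}$. By \eqref{Dual}, the same holds with $\prod S_k^k$ in place of $A$. The geometric mean gives (1).
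\end{proof}

\subsection{Two Algebraic Lemmas}

\begin{lemma}\label{LemKry}
Let $L\subset E$ be a subspace of dimension $j$, with $0<j<n$ and $\dim(L+\alpha L)\le j+1$. Then $L=\beta V_j$ for some $\beta\in E^\times$.
\end{lemma}

\begin{proof}
The case $j=1$ is clear. Let $j\geq2$. No proper non-zero subspace is stable under $\alpha$, so $L'=L\cap\alpha^{-1}L$ has dimension $j-1$. The space $L'+\alpha L'$ lies in $L$ and is larger than $L'$, so it equals $L$. By induction $L'=\beta V_{j-1}$, and then $L=\beta V_j$.
\end{proof}

For a fractional $R$-ideal $I$, let $b_k\Z$, with $b_k>0$, be the group of coefficients of $\theta^{k-1}$ in the elements of $I\cap V_k$. Since $\theta I\subset I$, the ratios $d_k=b_k/b_{k+1}$ are integers. We call $I$ \emph{centered} if $b_{m+1}=1$, and we put $D(I)=[I+R:I\cap R]$. The first step of the next proof is the usual count of the ideals of finite index in $\Z[x]$; compare \cite{Se}.

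\begin{lemma}\label{LemCent}
If $I$ is centered, then
\[
D(I)=\prod_{k\le m}b_k\prod_{k>m}b_k^{-1}=\prod_kd_k^{\kappa_k}.
\]
The number of centered, locally principal $I$ with $D(I)\le M$ is $\ll M^{2+\eps}$.
\end{lemma}

\begin{proof}
Choose a basis $b_kg_k$ of $I$, where $g_k\in\Q[\theta]$ is monic of degree $k-1$. Expand $\theta b_kg_k$ in this basis. We find integers $n_j$ with
\[
g_{k+1}=\theta g_k-\sum_{j\le k}n_j\frac{b_j}{b_k}g_j\qquad(1\leq k<n).
\]
So all the $g_k$ lie in $R$, and they form a basis of $R$. Since $b_k\in\Z$ for $k\le m$ and $b_k^{-1}\in\Z$ for $k>m$, the formula for $D(I)$ follows.

Fix the $d_k$. Given $I\cap V_k$ and its basis, the lattice $I\cap V_{k+1}$ depends only on the $n_j$ modulo $d_k$. So there are at most $\prod_{k\le m}d_k^k$ possibilities for $I\cap V_{m+1}$. This lattice generates $I\cap R$ as an $R$-module, as one sees from the leading coefficients.

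The dual ideal $I^\vee$ has invariants $b_k^\vee=b_{n+1-k}^{-1}$, so $b^\vee_{n-m}=1$. The same argument shows that there are at most $\prod_{k>m}d_k^{n-k}$ possibilities for $I^\vee\cap R=(I+R)^\vee$. Finally, as $I$ is locally principal, $I/(I\cap R)$ is a cyclic submodule of $(I+R)/(I\cap R)$. The latter has $D(I)$ elements. Altogether there are at most $\prod d_k^{2\kappa_k}$ ideals with the given $d_k$.

The series $\sum_ID(I)^{-\sigma}$ is an Euler product, and the argument above applies equally over each $\Z_q$. So for $\sigma>2$ every factor is $O(1)$, uniformly in $q$. Where $R_q$ is the maximal order, the factor is at most $\prod_{\mathfrak q\mid q}\sum_{j\in\Z}\Nr(\mathfrak q)^{-\sigma|j|}$, and the product of these over $q$ converges. The series is thus $O(1)$ for $\sigma>2$, which gives the count.
\end{proof}

\subsection{Counting from the Middle}

\begin{proof}[Proof of Proposition \ref{PropCount}\,(2)]
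Let $x\in Y(\mathbf S)$. Let $L_k$ be the span of the first $k$ of a set of vectors realizing the successive minima of $I(x)$. We have
\[
\frac{\mu_{m+2}}{\mu_m}=\frac{\lambda^2}{s_ms_{m+1}}\ge\frac\lambda{4c_0}.
\]
If $c_0$ is small, multiplication by $\theta$ sends the first $m$ vectors to vectors shorter than $\mu_{m+2}$. Hence $L_m+\alpha L_m=L_{m+1}$. By Lemma \ref{LemKry} we may multiply $x$ by an element of $E^\times$ so that $L_m=V_m$ and $L_{m+1}=V_{m+1}$. We then use rational and real scalars to make $I=I(x)$ centered and $\rho_{m+1}=1$.

For $k=m$, $m+1$ and $n$, compute the covolume of $I\cap V_k$ in two ways, by Minkowski's second theorem and by \eqref{Vand}:
\[
\prod_{j\le k}\mu_j\asymp\prod_{j\le k}b_j\lambda^{j-1}\rho_j .
\]
Comparing $k=m$ with $k=m+1$ gives $\mu_{m+1}\asymp\lambda^m$. Expressing the other minima through the $s_k$, we obtain
\[
\prod_{j\le m}b_j\rho_j\asymp\prod_{k\le m}S_k^k,\qquad\prod_{j>m}(b_j\rho_j)^{-1}\asymp\prod_{k>m}S_k^{n-k}.
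\]
We have $b_j,\rho_j\ge1$ for $j\le m$, and $b_j,\rho_j\le1$ for $j>m$. Put $M=\prod S_k^{\kappa_k}$. It follows that $D(I)\ll M$, and that $M^{-1}\ll\rho_j\ll M$ for all $j$. By Lemma \ref{LemCent} there are $\ll M^{2+\eps}$ choices of $I$, and the possible $x_\infty$ have volume $\ll M^\eps$. Therefore $\vol Y(\mathbf S)\ll v_pM^{2+\eps}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} E.~M. Baruch, \emph{A proof of Kirillov's conjecture}, Ann. of Math. 158 (2003), 207--252.

\bibitem{Be} J.~Bernstein, \emph{$P$-invariant distributions on $\GL(N)$ and the classification of unitary representations of $\GL(N)$ (non-Archimedean case)}, Lie Group Representations II, Lecture Notes in Math. 1041, Springer, 1984, 50--102.

\bibitem{BT} F.~Brumley and N.~Templier, \emph{Large values of cusp forms on $\GL_n$}, Selecta Math. 26 (2020).

\bibitem{CHM} W.~Casselman, H.~Hecht and D.~Mili\v{c}i\'c, \emph{Bruhat filtrations and Whittaker vectors for real groups}, The Mathematical Legacy of Harish-Chandra, Proc. Sympos. Pure Math. 68, 2000, 151--190.

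\bibitem{Ch} J.~Chai, \emph{Bessel functions and local converse conjecture of Jacquet}, arXiv:1407.5251.

\bibitem{CL} G.~Cornelissen and O.~Lorscheid, \emph{Toroidal automorphic forms, Waldspurger periods and double Dirichlet series}, arXiv:0906.5284.

\bibitem{ELMV} M.~Einsiedler, E.~Lindenstrauss, Ph.~Michel and A.~Venkatesh, \emph{Distribution of periodic torus orbits and Duke's theorem for cubic fields}, Ann. of Math. 173 (2011), 815--885.

\bibitem{JS} H.~Jacquet and J.~Shalika, \emph{On Euler products and the classification of automorphic representations I}, Amer. J. Math. 103 (1981), 499--558.

\bibitem{LV} H.~Larson and S.~Vemulapalli, \emph{Brill--Noether theory of smooth curves in the plane and on Hirzebruch surfaces}, preprint, 2024.

\bibitem{NV} P.~Nelson and A.~Venkatesh, \emph{The orbit method and analysis of automorphic forms}, Acta Math. 226 (2021), 1--209.

\bibitem{PS} D.~Prasad and R.~Schulze-Pillot, \emph{Generalised form of a conjecture of Jacquet and a local consequence}, J. Reine Angew. Math. 616 (2008), 219--236.

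\bibitem{Se} D.~Segal, \emph{Ideals of finite index in a polynomial ring}, Quart. J. Math. Oxford 48 (1997), 83--92.

\bibitem{Sh} J.~Shalika, \emph{The multiplicity one theorem for $\GL_n$}, Ann. of Math. 100 (1974), 171--193.

\bibitem{Wa} J.-L. Waldspurger, \emph{Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de sym\'etrie}, Compositio Math. 54 (1985), 173--242.

\bibitem{Wl} N.~Wallach, \emph{Real Reductive Groups I, II}, Academic Press, 1988, 1992.

\bibitem{Wi} F.~Wielonsky, \emph{S\'eries d'Eisenstein, int\'egrales toro\"idales et une formule de Hecke}, Enseign. Math. 31 (1985), 93--135.

\bibitem{Za} D.~Zagier, \emph{Eisenstein series and the Riemann zeta function}, Automorphic Forms, Representation Theory and Arithmetic (Bombay, 1979), Springer, 1981, 275--301.

\end{thebibliography}

\end{document}
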